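\documentclass[11pt, reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ind}{ind}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title[Phase-field approximation in every codimension]{Phase-field approximation of minimal submanifolds\\ in every codimension: integrality from stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Allen--Cahn equation and the abelian Higgs model give PDE constructions of min-max minimal varieties in codimension one and two. We introduce an approximation of the area functional that does this in every dimension and codimension. It is an explicit first order energy $E_\eps$ for maps from a closed Riemannian $n$-manifold to $\R^d$, where $1\le d\le n-1$. We prove that:
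\begin{itemize}
\item critical points with bounded energy and Morse index, which satisfy one scalar inequality of entropy type, concentrate as $\eps\downarrow0$ on a stationary \emph{integral} varifold of codimension $d$;
\item on every closed manifold, a min-max construction produces such critical points, and their limit is not zero.
\end{itemize}
The energy is built on the heat kernel of $\R^d$. This makes its second variation along translations of the target a substitute for Modica's inequality and for self-duality.
\end{abstract}

\maketitle

\section{Introduction}

A closed Riemannian manifold need not contain any area-minimizing submanifold of a given dimension, so minimal submanifolds are usually sought by min-max methods. These methods are simplest when area is replaced by an elliptic functional on a space of functions. This leads to the following question:
\begin{quote}
Can min-max minimal varieties of arbitrary dimension and codimension be obtained as limits of solutions of an elliptic PDE?
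\end{quote}
The natural class for the limit is that of stationary \emph{integral} varifolds. We answer the question affirmatively in this class.

\subsubsection*{The Almgren--Pitts approach}
Working directly on spaces of cycles, Almgren \cite{Alm} proved that a closed $n$-manifold carries a nonzero stationary integral varifold of each dimension $1\le k\le n-1$; see also Pitts \cite{Pit}. The Morse index of these varifolds was recently studied by Gaudet and Talipov \cite{GT}. Area satisfies no Palais--Smale condition on cycles, and the theory makes up for this with discretization, interpolation and local replacements.

\subsubsection*{Approximations in codimension one}
Hutchinson and Tonegawa \cite{HT} showed that solutions of the Allen--Cahn equation with bounded energy concentrate on stationary integral varifolds. Guaraco \cite{Gua} built a min-max theory on this fact, and Chodosh and Mantoulidis \cite{CM} used it to prove a multiplicity one theorem in dimension three. A second approximation, by nonlocal minimal surfaces, was developed by Caselli, Florit-Simon and Serra \cite{CFS} and by Chan, Dipierro, Serra and Valdinoci \cite{CDSV}; see \cite{DSTV} for dimensions up to seven. In \cite{CDSV} the estimates needed for the passage to the limit are all drawn from stability.

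\subsubsection*{Approximations in higher codimension}
In codimension two, Ginzburg--Landau solutions lead to stationary rectifiable varifolds \cite{BBO,Ste}, but these need not be integral \cite{PS2}. Pigati and Stern \cite{PS1} obtained integrality from the self-dual abelian Higgs model. For two-dimensional surfaces in any codimension there are parametric methods, such as the viscosity method of Rivi\`ere \cite{Riv}.

Less is known in general. There are $\Gamma$-convergence theorems for functionals of Ginzburg--Landau type \cite{ABO} and, in codimension three, for the $SU(2)$ Yang--Mills--Higgs energy \cite{PPS}. They do not describe the limits of saddle points. In \cite{CDSV}, higher codimension is singled out as a future direction, with sphere-valued fractional harmonic maps as a candidate. To our knowledge, when both the dimension and the codimension are at least three, no PDE has been shown to produce min-max integral varifolds.

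\subsubsection*{A new approach via Gaussian weights}
Two difficulties have to be overcome:
\begin{itemize}
\item The energy must concentrate on a set of the right dimension. In \cite{HT,PS1} this comes from a pointwise inequality of Modica type.
\item Every profile transversal to that set must carry an integer amount of energy. In \cite{HT} this comes from an ODE, and in \cite{PS1} from self-duality.
\end{itemize}
We follow \cite{CDSV} in relying on stability, and we choose an energy for which stability resolves both points.

\subsection{The energy}
Throughout, $(M,g)$ is a closed connected Riemannian manifold of dimension $n\ge2$. We fix an integer $d$ and an exponent $p$ with
\[
1\le d\le n-1,\qquad k:=n-d,\qquad p>n .
\]
For $\eps>0$ and $u\in W^{1,p}(M;\R^d)$ we define
\begin{equation}\label{energy}
E_\eps(u):=\int_M W_\eps(u)\,F(\nabla u),\qquad F(\nabla u):=\Big(\frac{p-d+|\nabla u|^2}{p}\Big)^{p/2},
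\end{equation}
where
\[
W_\eps(y):=\Gamma_\eps(y)+\eps^p,\qquad \Gamma_\eps(y):=(2\pi\eps^2)^{-d/2}\exp\Big(-\frac{|y|^2}{2\eps^2}\Big).
\]
The constant $\eps^p$ serves only to keep the functional elliptic for large $|u|$. Critical points of $E_\eps$ are smooth (Lemma \ref{lem:reg}). We write $\ind(u)$ for the Morse index, that is, the largest dimension of a space of smooth maps on which $E_\eps''(u)$ is negative definite.

By the inequality of arithmetic and geometric means, $F(\nabla u)$ is at least the product of the $d$ singular values of $\nabla u$. Equality holds exactly when $\nabla u^1,\dots,\nabla u^d$ are orthonormal. For smooth $u$, the coarea formula then gives
\[
E_\eps(u)\ge\int_{\R^d}\mathcal H^{k}\big(u^{-1}(y)\big)\,\Gamma_\eps(y)\,dy .
\]
So one should think of $u$ as a system of normal coordinates for the submanifold $\{u=0\}$. The Allen--Cahn energy of $\tanh(u/\sqrt2\eps)$ has the form \eqref{energy} too, with $d=1$, $p=2$ and a different weight.

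\subsection{Main results}
The first theorem describes the limits of critical points. The derivative $\partial_\eps E_\eps(u)$ is always taken with $u$ fixed.

\begin{theorem}\label{thm1}
Let $\eps_j\downarrow0$, and let $u_j$ be critical points of $E_{\eps_j}$. Assume that, for some constants $\Lambda$ and $m$, each pair $(u,\eps)=(u_j,\eps_j)$ satisfies
\begin{equation}\label{H}
E_\eps(u)\le\Lambda,\qquad \ind(u)\le m,\qquad \eps\,\partial_\eps E_\eps(u)\le\frac{\Lambda}{|\log\eps|}.
\end{equation}
Then there is a stationary integral $k$-varifold $V$ in $M$ such that, along a subsequence,
\[
W_{\eps_j}(u_j)F(\nabla u_j)\,d{\rm Vol}\rightharpoonup\|V\|\qquad\text{as measures.}
\]
Moreover:
\begin{itemize}
\item[(i)] The Morse index of $V$, computed on normal vector fields compactly supported in its regular set, is at most $m$.
\item[(ii)] If $M$ is oriented, the forms $u_j^*(\Gamma_{\eps_j}\,dy^1\wedge\dots\wedge dy^d)$ subconverge as currents to an integral $k$-cycle $J$, and $V=|J|+2V'$ for some integral varifold $V'$.
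\end{itemize}
\end{theorem}

The second theorem shows that min-max solutions satisfy these hypotheses.

\begin{theorem}\label{thm2}
There exist constants $0<c_0<C_0$, a sequence $\eps_j\downarrow0$, and critical points $u_j$ of $E_{\eps_j}$ such that each pair $(u,\eps)=(u_j,\eps_j)$ satisfies
\[
c_0\le E_\eps(u)\le C_0,\qquad \ind(u)\le d,\qquad \eps\,\partial_\eps E_\eps(u)\le\frac{4C_0}{|\log\eps|}.
\]
\end{theorem}

\begin{corollary}\label{cor}
On every closed Riemannian $n$-manifold, and for every $1\le k\le n-1$, there is a sequence of min-max critical points of \eqref{energy} whose energy concentrates on a nonzero stationary integral $k$-varifold. The regular part of this varifold has Morse index at most $n-k$.
\end{corollary}

\begin{remark}
The bare existence of a stationary integral varifold is Almgren's theorem. The new content is the approximation theory in Theorems \ref{thm1} and \ref{thm2}, which is the counterpart in all codimensions of \cite{HT} and \cite{PS1}. Its proof does not use Almgren--Pitts theory.
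\end{remark}

\begin{remark}
The last inequality in \eqref{H} is an entropy condition, of the kind obtained from Struwe's monotonicity trick \cite{Str} in \cite{Lam,Riv}. For the Allen--Cahn energy, $\eps\partial_\eps E_\eps$ is the total discrepancy, which Modica's inequality bounds from above.
\end{remark}

\subsection{The heat equation and the role of stability}
The Gaussian satisfies $\eps\partial_\eps\Gamma_\eps=\eps^2\Delta\Gamma_\eps$, and $F(\nabla u)$ does not change when a constant is added to $u$. Ignoring the term $\eps^p$, we therefore have
\[
\eps\,\partial_\eps E_\eps(u)=\eps^2\sum_{a=1}^dE_\eps''(u)[\mathbf e_a,\mathbf e_a],
\]
where $\mathbf e_1,\dots,\mathbf e_d$ are the constant unit vectors. The entropy condition says that the left side is almost nonpositive. Stability says that each term on the right is nonnegative. Hence the constant vectors are almost Jacobi fields. A direct computation shows that they are Jacobi fields only if $\nabla u^1,\dots,\nabla u^d$ are orthonormal. In flat space such a solution is affine, and its energy per unit area is exactly one.

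Summing the second variation over a distinguished family of vector fields goes back to Lawson and Simons \cite{LS}. Its use in the borderline case of zero trace is modeled on Chen's theorem on stable harmonic maps into $\mathbb S^2$ \cite{Che}. We have not seen the energy \eqref{energy} before.

\subsection{Scope of the results and future directions}
Unlike the convergence theorems of \cite{HT,PS1}, Theorem \ref{thm1} assumes an index bound and an entropy condition. We make no claim about arbitrary critical points, or about the regularity of $V$ beyond integrality. Our energy is local, and we do not treat the fractional harmonic maps suggested in \cite{CDSV}. Natural next problems are to compare the min-max values of $E_\eps$ with Almgren's widths, and to study the spectrum defined by the symmetry $u\mapsto-u$.

\section{Overview of the proofs and organization of the paper}

The rest of the paper has two parts, followed by an appendix with two standard lemmas:
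\begin{itemize}
\item Integrality from stability (Section \ref{sec:conv}), where Theorem \ref{thm1} is proved;
\item The min-max construction (Section \ref{sec:minmax}), where Theorem \ref{thm2} is proved.
\end{itemize}

\subsection{Main ideas in Section \ref{sec:conv}}
A $d\times d$ matrix $D$, which we call the discrepancy, measures the failure of $\nabla u^1,\dots,\nabla u^d$ to be orthonormal.

\step{Step 1: Localizing the entropy condition.}
We test stability with cut-off constant vectors. This turns the entropy condition into an upper bound for all local averages of $\tr D$ (Proposition \ref{prop:disc}). The balls where stability fails are shown to carry negligible energy.

\step{Step 2: Flatness at scale $\eps$.}
The Cauchy--Schwarz inequality for the second variation shows that the whole matrix $D$ tends to zero (Proposition \ref{prop:D}). It follows that $u$ is almost affine near most points (Proposition \ref{prop:flat}).

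\step{Step 3: Rectifiability.}
We integrate the logarithm of the energy ratio over all centers. Each dyadic scale then costs $O(1/|\log\eps|)$, and there are $O(|\log\eps|)$ scales. So the limit has positive density (Proposition \ref{prop:rect}).

\step{Step 4: Integrality.}
On most slices normal to the limit, the energy is a sum of disjoint Gaussian bumps of mass one.

\subsection{Main ideas in Section \ref{sec:minmax}}

\step{Step 1: Bounds for the width.}
The translates of a piecewise linear map form a $d$-parameter family with bounded energy. A degree argument with random simplices bounds the width from below (Lemma \ref{lem:waist}).

\step{Step 2: Index and entropy together.}
We restrict $E_\eps$ to finite-dimensional spaces and differentiate the width in $\log\eps$. Then we let the dimension go to infinity.

\section{Integrality from stability}\label{sec:conv}

\subsection{Notation and preliminaries}
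In this section $(u,\eps)=(u_j,\eps_j)$ is as in Theorem \ref{thm1}, with $j$ large. We omit $j$ when possible. Constants $C$ depend only on $M,g,d,p,\Lambda,m$, unless further dependence is shown. We put $\delta:=1/|\log\eps|$, $U:=u/\eps$, $F=F(\nabla u)$, and
\[
e_1:=\Gamma_\eps(u)F,\qquad e_2:=\eps^pF,\qquad e:=e_1+e_2,\qquad \mu:=e\,d{\rm Vol},\qquad \xi:=(|U|^2-d)\,e_1 .
\]
Then $\xi=\eps^2\Delta W_\eps(u)F$, and the entropy condition reads
\begin{equation}\label{ent}
\int\xi+p\int e_2\le\Lambda\delta .
\end{equation}
We also define
\[
\kappa:=\frac p{p-d+|\nabla u|^2},\qquad S_{ab}:=\kappa\,\nabla u^a\cdot\nabla u^b,\qquad \widehat S:=\kappa\sum_a du^a\otimes du^a,\qquad D:=S-I_d .
\]
The forms $S$ and $\widehat S$ are nonnegative and have the same nonzero eigenvalues. We have $\tr S<p$ and $\kappa(1+|\nabla u|)\le C$. Also, $D=0$ exactly when $\nabla u^1,\dots,\nabla u^d$ are orthonormal, and then $F=\kappa=1$.

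The first variation of $E_\eps$ gives
\begin{equation}\label{EL}
\int e\kappa\,\nabla u\cdot\nabla\eta=\frac1\eps\int e_1\,U\cdot\eta\qquad\text{for all Lipschitz }\eta:M\to\R^d .
\end{equation}
With $w:=\log W_\eps$, the Euler--Lagrange operator is $-W_\eps(u)\big[\dv(F\kappa\nabla u)+F\,D\,\nabla w(u)\big]$. Thus
\begin{equation}\label{PDE}
\dv(F\kappa\nabla u)+F\,D\,\nabla w(u)=0 .
\end{equation}
Inner variations show that the stress tensor $T:=e\,(g-\widehat S)$ is divergence free. The second variation is
\begin{equation}\label{Q}
Q(\eta)=\int F\,\nabla^2W_\eps(u)[\eta,\eta]+2F\kappa\,(\nabla W_\eps(u)\cdot\eta)\,\nabla u\cdot\nabla\eta
+e\Big(\kappa|\nabla\eta|^2+\frac{p-2}{p}\kappa^2(\nabla u\cdot\nabla\eta)^2\Big).
\end{equation}
Differentiate the Euler--Lagrange operator in the constant direction $\mathbf e_a$ and use \eqref{PDE}. For the bilinear form associated with $Q$, this gives
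\begin{equation}\label{Jac}
Q(\mathbf e_a,\eta)=-\int e\;\eta\cdot D\,\nabla^2w(u)\,\mathbf e_a .
\end{equation}

The following lemma is proved in the appendix.

\begin{lemma}\label{lem:reg}
Let $R,K\ge1$, $u\in W^{1,p}(M;\R^d)$ and $\eps\le\eps_0(M,g)$.
\begin{itemize}
\item[(a)] If $|U(x)|\le R$, then $\mu(B_\eps(x))\ge c(R)\,\eps^k$, with $c(R)>0$.
\item[(b)] If $u$ is a critical point, then it is smooth. If moreover $|U(x)|\le R$ and $\mu(B_\eps(x))\le K\eps^k$, then
\[
|U|\le R+1\quad\text{and}\quad|\nabla u|+\eps|\nabla^2u|\le C(R,K)\qquad\text{in }B_{c\eps}(x),
\]
for some $c=c(R,K)\in(0,1)$.
\end{itemize}
\end{lemma}

Fix a smooth nonincreasing function $\varphi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $\sqrt{1-\varphi}$ Lipschitz. Fix also a small $r_0=r_0(M,g)<1$. For $r\le r_0$ let
\[
\varphi_{x,r}:=\varphi\big(\dist(x,\cdot)/r\big),\qquad h(x,r):=\int\varphi_{x,r}\,d\mu .
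\]
Covering $B_{2r}(y)$ by a bounded number of balls of radius $r/2$, we see that
\begin{equation}\label{cover}
\int_{B_{2r}(y)}\frac{d\mu(x)}{\mu(B_r(x))}\le C .
\end{equation}

\begin{lemma}\label{lem:first}
For $r\le r_0$ and every Lipschitz function $\Phi:M\to[0,1]$,
\begin{align}
\int|U|^2e_1&\le p\Lambda,\label{moment}\\
\int\Phi\,\tr D\,d\mu&\le\int\Phi\,\xi+p\int e_2+C\eps+C\eps\|\nabla\Phi\|_\infty\Big(1+|\log\eps|\int e_2\Big),\label{dil}\\
r\,\partial_rh(x,r)&\ge(k-Cr^2)\,h(x,r)-\int\varphi_{x,r}\tr D\,d\mu.\label{mono}
\end{align}
\end{lemma}

\begin{proof}
Taking $\eta=u$ in \eqref{EL} gives $\int|U|^2e_1=\int e\tr S$. This proves \eqref{moment}.

For \eqref{dil}, let $R:=|\log\eps|$ and $Y(z):=z\min\{1,R/|z|\}$. The matrix $\nabla Y$ is symmetric and nonnegative, and it is the identity for $|z|<R$. Take $\eta=\eps\Phi Y(U)$ in \eqref{EL} and drop nonnegative terms on the left. We get
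\[
\int_{\{|U|<R\}}\Phi\,e_1\tr S\le\int\Phi|U|^2e_1+C\eps\|\nabla\Phi\|_\infty\Big(\int|U|e_1+R\int e_2\Big).
\]
On $\{|U|\ge R\}$ we have $e_1\le\eps e_2$, since $\eps$ is small. So \eqref{dil} follows from \eqref{moment} and $\tr D\le p$.

For \eqref{mono}, let $\rho:=\dist(x,\cdot)$ and test $\dv T=0$ with $\varphi_{x,r}\,\rho\nabla\rho$. Since $\tr(g-\widehat S)=k-\tr D$,
\[
0=\int\varphi_{x,r}\big(k-\tr D+O(r^2)\big)\,d\mu+\int\frac\rho r\,\varphi'\Big(\frac\rho r\Big)\big(1-\widehat S(\nabla\rho,\nabla\rho)\big)\,d\mu .
\]
The last integral is at least $-r\partial_rh$, because $\varphi'\le0$ and $\widehat S\ge0$.
\end{proof}

\subsection{The discrepancy estimate}
Call a ball \emph{unstable} if $Q(\eta)<0$ for some $\eta$ supported in it. Choose a maximal disjoint family of unstable balls $B_{\sqrt\eps}(x_i)$. It has at most $m$ members. For $\lambda>0$ put
\[
Z_\lambda:=\bigcup_iB_{\lambda\sqrt\eps}(x_i).
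\]
Every unstable ball of radius $\sqrt\eps$ is contained in $Z_3$.

\begin{lemma}\label{lem:stab}
There is a constant $C_1$ such that
\begin{equation}\label{Qprime}
Q'(\eta):=Q(\eta)+\frac{C_1}\eps\int|\eta|^2d\mu\ge0\qquad\text{for all Lipschitz $\eta$ vanishing on $Z_3$.}
\end{equation}
If $\zeta$ is a Lipschitz function with $|\zeta|\le2$ and $\eps\|\nabla\zeta\|_\infty\le1$, then
\begin{equation}\label{trace}
\Big|\sum_aQ'(\eps\zeta\mathbf e_a)-\int\zeta^2\xi\Big|\le C\eps\,(1+\|\nabla\zeta\|_\infty).
\end{equation}
Consequently, every Lipschitz function $\zeta$ with $|\zeta|\le2$ that vanishes on $Z_3$ satisfies
\begin{equation}\label{stab}
\int\zeta^2\xi\ge-C\eps\,(1+\|\nabla\zeta\|_\infty).
\end{equation}
\end{lemma}

\begin{proof}
Choose functions $\chi_i$, supported in balls of radius $\sqrt\eps$, with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le C/\eps$. Since $\sum\chi_i\nabla\chi_i=0$, formula \eqref{Q} gives
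\[
\sum_iQ(\chi_i\eta)\le Q(\eta)+\frac C\eps\int|\eta|^2d\mu .
\]
If $\eta$ vanishes on $Z_3$, every term on the left is nonnegative. This proves \eqref{Qprime}.

Now take $\eta=\eps\zeta\mathbf e_a$ in \eqref{Q} and sum over $a$. The first term gives $\int\zeta^2\xi$. The others are bounded by
\[
C\eps\|\nabla\zeta\|_\infty\int|U|e_1+C\eps^2\|\nabla\zeta\|_\infty^2 .
\]
With \eqref{moment}, this proves \eqref{trace}. Inequality \eqref{stab} follows when $\eps\|\nabla\zeta\|_\infty\le1$. Otherwise it is trivial, because $\xi\ge-d\,e$.
\end{proof}

\begin{proposition}\label{prop:disc}
We have
\begin{equation}\label{small}
\mu(Z_5)+\int e_2\le C\delta .
\end{equation}
Moreover, for every Lipschitz function $\Phi:M\to[0,1]$,
\begin{equation}\label{key}
\max\Big\{\int\Phi\,\xi,\ \int\Phi\,\tr D\,d\mu\Big\}\le C\big(\delta+\eps\|\nabla\Phi\|_\infty\big).
\end{equation}
\end{proposition}

\begin{proof}
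\step{Step 1: The unstable balls carry little energy.}
Let $\alpha:=1/(4m^2+4)$. The intervals $[\eps^{1/2-i\alpha},\eps^{1/2-(i+1)\alpha})$, for $0\le i\le m^2$, are disjoint. So one of them, say $[r_1,r_2)$, contains no distance between two of the points $x_i$. Choose a maximal subset $\{y_l\}$ of these points with mutual distances at least $r_2$. Each $x_i$ is within distance $r_1$ of some $y_l$. Hence $Z_5\subset\bigcup_lB_{6r_1}(y_l)$.

For $6r_1\le r\le r_2/4$, the function $\Phi_r:=\sum_l\varphi_{y_l,r}$ takes values in $[0,1]$ and equals $1$ on $Z_5$. Apply \eqref{stab} to $\zeta=\sqrt{1-\Phi_r}$ and subtract the result from \eqref{ent}. We obtain
\[
\int\Phi_r\,\xi+p\int e_2\le\Lambda\delta+C\sqrt\eps .
\]
By \eqref{dil}, it follows that $\int\Phi_r\tr D\,d\mu\le C_2\delta$. By \eqref{mono} and $k\ge1$, the function $H(r):=\int\Phi_r\,d\mu$ satisfies $rH'\ge H/2-C_2\delta$. Thus $r^{-1/2}(H-2C_2\delta)$ is nondecreasing, and
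\[
\mu(Z_5)\le H(6r_1)\le2C_2\delta+\Lambda\,(24\,\eps^\alpha)^{1/2}\le C\delta .
\]

\step{Step 2: Conclusion.}
Fix $\zeta_0:M\to[0,1]$ with
\begin{equation}\label{zeta0}
\zeta_0=0\text{ on }Z_3,\qquad\zeta_0=1\text{ outside }Z_4,\qquad|\nabla\zeta_0|\le C/\sqrt\eps .
\end{equation}
Let $\zeta$ be any Lipschitz function with $|\zeta|\le2$. Apply \eqref{stab} to $\zeta\zeta_0$, and use $\xi\ge-d\,e$ on $Z_4$. By Step 1,
\[
\int\zeta^2\xi\ge-C\big(\delta+\eps\|\nabla\zeta\|_\infty\big).
\]
For $\zeta=1$, this and \eqref{ent} give $\int e_2\le C\delta$. For $\zeta=\sqrt{2-\Phi}$, they give the bound for $\int\Phi\xi$. The bound for $\int\Phi\tr D\,d\mu$ now follows from \eqref{dil}.
\end{proof}

We record that \eqref{moment} and \eqref{small} imply
\begin{equation}\label{tail}
\mu(\{|U|>R\})\le CR^{-2}+C\delta .
\end{equation}

\subsection{Flatness at scale $\eps$}
We first check that Lemma \ref{lem:reg}(b) applies at most points.

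\begin{lemma}\label{lem:heavy}
For $L,K\ge1$, let $\mathcal B_{L,K}:=\{x:\mu(B_{L\eps}(x))>K\eps^k\}$. Then, for each $L$,
\[
\lim_{K\to\infty}\limsup_{j\to\infty}\mu(\mathcal B_{L,K})=0 .
\]
\end{lemma}

\begin{proof}
The set $\mathcal B_{L,K}$ is covered by at most $\Lambda/(K\eps^k)$ balls of radius $2L\eps$. Given $\lambda\ge1$, let
\[
\Phi:=\big(1-\dist(\cdot,\mathcal B_{L,K})/(\lambda\eps)\big)_+ .
\]
Its support has volume at most $C(L+\lambda)^n\eps^d/K$. Since $\tr D\to p-d>0$ as $|\nabla u|\to\infty$, we have pointwise
\[
e\tr D\ge\tfrac12(p-d)\,e-C\eps^{-d}.
\]
So \eqref{key} gives $\mu(\mathcal B_{L,K})\le C\delta+C/\lambda+C(L+\lambda)^n/K$. Let $j$, $K$ and $\lambda$ tend to infinity, in this order.
\end{proof}

\begin{proposition}\label{prop:D}
We have $\int|D|\,d\mu\to0$ as $j\to\infty$.
\end{proposition}

\begin{proof}
Fix $R,K\ge1$, and let
\[
G:=\{|U|\le R\}\setminus(\mathcal B_{1,K}\cup Z_5).
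\]
The matrix $D$ is bounded. By \eqref{small}, \eqref{tail} and Lemma \ref{lem:heavy}, it is therefore enough to show that $\int_G|D|^2d\mu\to0$.

With $c$ from Lemma \ref{lem:reg}(b), put
\[
\chi:=\big(1-\dist(\cdot,G)/(c\eps)\big)_+,\qquad\eta_a:=\eps\chi\,D\mathbf e_a .
\]
On the support of $\chi$ we have $|U|\le R+1$ and $\zeta_0=1$, where $\zeta_0$ is as in \eqref{zeta0}. Also $\eps^{-1}|\eta_a|+|\nabla\eta_a|\le C(R,K)$. Hence $Q'(\eta_a)\le C(R,K)$ by \eqref{Q}.

The numbers $Q'(\eps\zeta_0\mathbf e_a)$ are nonnegative by \eqref{Qprime}. Their sum is at most $C\delta$, by \eqref{trace} and by \eqref{key} with $\Phi=\zeta_0^2$. The Cauchy--Schwarz inequality for the nonnegative form \eqref{Qprime} gives
\[
|Q'(\eps\zeta_0\mathbf e_a,\eta_a)|\le C(R,K)\sqrt\delta .
\]
On the other hand, by \eqref{Jac},
\[
Q'(\eps\zeta_0\mathbf e_a,\eta_a)=\int\chi\,(D\mathbf e_a)\cdot D\big(-\eps^2\nabla^2w(u)\big)\mathbf e_a\,d\mu+O(\eps).
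\]
Since $\Gamma_\eps$ is a Gaussian, $-\eps^2\nabla^2w(u)\to I_d$ uniformly on $\{|U|\le R+1\}$. Summing over $a$, we conclude that $\int\chi|D|^2d\mu\to0$.
\end{proof}

For $R\ge1$, we call a point $x$ \emph{$R$-flat} if $|U(x)|\le R$ and there is a linear map $A:T_xM\to\R^d$ with $AA^T=I_d$ such that
\[
\big\|U(\exp_x(\eps\,\cdot))-U(x)-A\big\|_{C^1(B_{10R})}\le R^{-3}.
\]

\begin{proposition}\label{prop:flat}
We have $\limsup_j\mu(\{x: x\text{ is not $R$-flat}\})\le CR^{-2}$.
\end{proposition}

\begin{proof}
Let $L:=20R$. By \eqref{cover}, Fubini's theorem and Proposition \ref{prop:D},
\[
\int\frac1{\mu(B_{L\eps}(x))}\Big(\int_{B_{L\eps}(x)}|D|\,d\mu\Big)d\mu(x)\le C\int|D|\,d\mu\to0 .
\]
In view of \eqref{tail} and Lemma \ref{lem:heavy}, it suffices to prove the following. If $K$ is fixed and the points $x_j$ satisfy
\[
|U(x_j)|\le R,\qquad\mu(B_{L\eps}(x_j))\le K\eps^k,\qquad\eps^{-k}\int_{B_{L\eps}(x_j)}|D|\,d\mu\to0,
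\]
then $x_j$ is $R$-flat along a subsequence.

Let $v_j:=U(\exp_{x_j}(\eps\,\cdot))$. Suppose that $|v_j|\le12R$ on a closed ball $\overline B_\rho$ with $0\le\rho\le10R$. This is true for $\rho=0$. Lemma \ref{lem:reg}(b) gives uniform $C^2$ bounds on $\overline B_{\rho+c}$, with $c\in(0,1)$ depending only on $R$ and $K$. So a subsequence converges there in $C^1$ to a map $v$.

On this ball $\eps^de$ is bounded below. Hence $v$ has zero discrepancy, that is, $\nabla v\nabla v^T=I_d$. In particular $v$ is $1$-Lipschitz, and $|v_j|\le12R$ on $\overline B_{\rho+c}$ for large $j$. After finitely many repetitions, $v_j\to v$ in $C^1(\overline B_{10R})$.

Passing to the limit in \eqref{PDE} gives $\Delta v=0$. Since $|\nabla v|^2=d$, we get $2|\nabla^2v|^2=\Delta|\nabla v|^2=0$. So $v$ is affine, as required.
\end{proof}

\subsection{Rectifiability of the limit}
Let $P_j(x):=\ker du_j(x)$ where $du_j$ has rank $d$. Extend $P_j$ measurably to a field of $k$-planes on $M$, and identify planes with orthogonal projections. Since $S$ and $\widehat S$ have the same nonzero eigenvalues,
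\begin{equation}\label{proj}
|g-\widehat S-P_j|\le C|D| .
\end{equation}
Let $V_j$ be the $k$-varifold with weight $\mu_j$ and plane field $P_j$. Passing to a subsequence, we may assume that $V_j\to V$. Then $\mu_j\rightharpoonup\|V\|$.

\begin{proposition}\label{prop:rect}
The varifold $V$ is stationary and rectifiable.
\end{proposition}

\begin{proof}
Stationarity follows from $\dv T=0$, \eqref{proj} and Proposition \ref{prop:D}. By Allard's theorem \cite[5.5]{All}, a stationary $k$-varifold is rectifiable if its $k$-dimensional density is positive almost everywhere. We prove that this is the case.

Put $\Theta(x,r):=\exp(C_3r^2)\,r^{-k}h(x,r)$. If $C_3$ is large, \eqref{mono} gives
\[
r\,\partial_r\log\Theta(x,r)\ge-\frac1{h(x,r)}\int\varphi_{x,r}\tr D\,d\mu .
\]
Fix $R\ge1$ and define
\[
I(r):=\int_{\{|U|\le R\}}\max\{-\log\Theta(x,r),0\}\,d\mu(x).
\]
By Fubini's theorem, for almost every $r$ we have $rI'(r)\le\int\Psi_r\tr D\,d\mu$, where
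\[
\Psi_r(y):=\int_{\{|U|\le R\}\cap\{\Theta(\cdot,r)<1\}}\frac{\varphi_{x,r}(y)}{h(x,r)}\,d\mu(x).
\]
By \eqref{cover}, $0\le\Psi_r\le C$ and $|\nabla\Psi_r|\le C/r$. So \eqref{key} yields
\[
rI'(r)\le C\Big(\frac1{|\log\eps|}+\frac\eps r\Big).
\]
Lemma \ref{lem:reg}(a) gives $I(\eps)\le C(R)$. Integrating, we find that $I(r)\le C(R)$ for $\eps\le r\le r_0$. With \eqref{tail}, this shows that for $0<\lambda<1$
\[
\mu\big(\{\Theta(\cdot,r)<\lambda\}\big)\le CR^{-2}+C\delta+C(R)/|\log\lambda| .
\]
For fixed $r$, the functions $\Theta(\cdot,r)$ converge uniformly as $j\to\infty$ to the corresponding function $\Theta_V(\cdot,r)$ of $\|V\|$. Hence
\[
\|V\|\big(\{\Theta_V(\cdot,r)<\lambda/2\}\big)\le CR^{-2}+C(R)/|\log\lambda| .
\]
Letting $r\downarrow0$ and using Fatou's lemma, the same bound holds for the set of points of density zero. Finally let $\lambda\downarrow0$, and then $R\to\infty$.
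\end{proof}

\subsection{Completion of proof of Theorem \ref{thm1}}
It remains to prove integrality, (ii) and (i). The reduction to a normal slice follows Allard \cite{All2}; compare \cite{PS1}. The use of inner variations for (i) follows Gaspar \cite{Gas}.

\step{Step 1: Blow-up at a typical point.}
Pass to a further subsequence so that, for each integer $R\ge1$, the restriction of $\mu_j$ to the points that are not $R$-flat converges to a measure $b_R\|V\|$. By Proposition \ref{prop:flat}, $\sum_R\int b_R\,d\|V\|<\infty$. So $b_R\to0$ almost everywhere.

The forms $\omega_j:=u_j^*(\Gamma_{\eps_j}dy^1\wedge\dots\wedge dy^d)$ are closed and satisfy $|\omega_j|\le e$. We may assume that they converge to $\beta\|V\|$, for a bounded field of $d$-covectors $\beta$.

Almost every point $x_0$ has the following properties. It is a Lebesgue point of $\beta$ and of every $b_R$, we have $b_R(x_0)\to0$, and $V$ has at $x_0$ a tangent plane $P$ with multiplicity $\theta\in(0,\infty)$. Fix such a point and a large integer $R$.

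Take normal coordinates $(y,z)\in P\times P^\perp=\R^k\times\R^d$ at $x_0$, and dilate them by $1/r_j$. Multiply the measures by $r_j^{-k}$, and let $\tilde e_j$ be the Lebesgue density of the rescaled $\mu_j$. If $r_j\downarrow0$ slowly enough, then:
\begin{itemize}
\item $\eps_j/r_j\to0$ and $r_j^{-k}\int|D|\,d\mu_j\to0$;
\item the rescaled varifolds converge to $\theta|P|$;
\item the rescaled energy of the points that are not $R$-flat converges to $b_R(x_0)\theta\,\mathcal H^k|_P$;
\item the rescaled forms converge to $\beta(x_0)\theta\,\mathcal H^k|_P$.
\end{itemize}
In particular $\tilde e_j|P_j-P|\to0$ in $L^1_{\rm loc}$. Where it is not zero, $\omega_j$ is a simple form with kernel $P_j$. Therefore $\theta\beta(x_0)=\sigma\,dz^1\wedge\dots\wedge dz^d$ for a real number $\sigma$ with $|\sigma|\le\theta$.

\step{Step 2: Most slices have the same energy.}
Fix $\psi\in C_c^\infty(B_1^d;[0,1])$ with $\psi=1$ on $B^d_{1/2}$. For $y\in B_1^k$ let
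\[
\theta_j(y):=\int\psi(z)\,\tilde e_j(y,z)\,dz,\qquad\sigma_j(y):=\int_{\{y\}\times B_1^d}\psi\,\omega_j .
\]
These functions converge to $\theta$ and $\sigma$ in the sense of distributions.

By \eqref{proj} and Step 1, the rescaled stress tensor differs from $\tilde e_jP$ by a term tending to zero in $L^1_{\rm loc}$. The rescaled metrics converge smoothly to the Euclidean one. Test $\dv T=0$ with fields $\psi(z)X(y)$, where $X$ takes values in $P$. We get
\[
\nabla\theta_j=\dv A_j+a_j,
\]
with $A_j$ and $a_j$ smooth and tending to zero in $L^1(B_1^k)$. By Lemma \ref{lem:const}, $\theta_j\to\theta$ in measure.

Since $\omega_j$ is closed, Stokes' theorem gives $|\nabla\sigma_j|\le C\int|\nabla\psi|\,\tilde e_j\,dz$. The right side tends to zero in $L^1(B_1^k)$. So $\sigma_j\to\sigma$ in $L^1$.

\step{Step 3: Counting sheets.}
Call $(y,z)\in B_1^k\times B_1^d$ \emph{good} if it is $R$-flat, $|z|\le1/4$ and $|P_j-P|\le R^{-3}$. By Steps 1 and 2, for large $j$ we can choose $y_j$ with $\theta_j(y_j)\to\theta$ and $\sigma_j(y_j)\to\sigma$, and such that
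\[
\int_{\{z\,:\,(y_j,z)\text{ is not good}\}}\tilde e_j(y_j,z)\,dz\le2\theta\,b_R(x_0)+1/R .
\]
We now work on this slice and measure lengths in units of $\eps_j/r_j$. We write $o_R(1)$ for quantities that tend to zero when first $j\to\infty$ and then $R\to\infty$.

On the disc of radius $9R$ about a good point, $U$ is within $CR^{-2}$ in $C^1$ of an affine isometry of $\R^d$. This isometry has modulus at most $R$ at the center. Also $F=1+O(R^{-2})$ on the disc. Hence the concentric disc of radius $3R$ carries energy $1+o_R(1)$, and the integral of $\omega_j$ over it is $\pm1+o_R(1)$. Moreover, every good point of the larger disc lies in the smaller one, because $|U|\le R$ at good points.

Take a maximal $6R$-separated set of good points on the slice, and let $q$ be its cardinality. The discs of radius $3R$ about these points are disjoint and cover all good points. Therefore
\[
\theta=q\,(1+o_R(1))+o_R(1),\qquad\sigma=\sum_{i=1}^q(\pm1)+(q+1)\,o_R(1).
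\]
The first identity shows that $q$ stays bounded. Letting $R\to\infty$, we conclude that $\theta$ and $\sigma$ are integers of the same parity.

So $V$ is integral. If $M$ is oriented, the limit of the closed forms $\omega_j$ is a rectifiable cycle with multiplicity $|\sigma|$, and $\theta-|\sigma|$ is a nonnegative even integer. This proves (ii).

\step{Step 4: The Morse index.}
Let $X$ be a normal vector field compactly supported in the regular set of $V$. Extend it to a thin tubular neighborhood, linearly in $X$ and with vanishing normal derivative along the regular set. Let $\phi_t$ be its flow, and put $g_t:=\phi_t^*g$. Since $u$ is critical, $Q(du(X))$ is the second derivative at $t=0$ of
\[
E_\eps(u\circ\phi_t^{-1})=\int\Big(1+\frac{\tr_{g_t}\widehat S-\tr_g\widehat S}p\Big)^{p/2}\frac{d{\rm Vol}_{g_t}}{d{\rm Vol}_g}\,d\mu .
\]
By \eqref{proj} and Proposition \ref{prop:D}, it converges to the second derivative at $t=0$ of
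\[
\int\Big(1+\frac{\tr(G_t-I_d)}p\Big)^{p/2}\frac{d{\rm Vol}_{g_t}}{d{\rm Vol}_g}\,dV(x,P).
\]
Here $G_t$ is the Gram matrix, in the metric $g_t$, of a $g$-orthonormal basis of the covectors annihilating $P$.

Our choice of extension gives $G_t=I_d+O(t^2)$. So the first factor equals $\sqrt{\det G_t}+O(t^4)$. The product $\sqrt{\det G_t}\,d{\rm Vol}_{g_t}/d{\rm Vol}_g$ is the Jacobian of $\phi_t$ along $P$. Hence $Q(du_j(X))\to\delta^2V(X)$, where $\delta^2V$ is the second variation of $V$. If $\delta^2V$ were negative definite on an $(m+1)$-dimensional space of such fields, we would get $\ind(u_j)>m$ for large $j$. This proves (i). \qed

\section{The min-max construction}\label{sec:minmax}

\subsection{Bounds for the width}
Triangulate $M$ smoothly. Let $f:M\to\R^d$ be continuous and affine on each simplex, with values at the vertices in general position. Then $f$ is Lipschitz and has rank $d$ on each $n$-simplex. So it pushes the volume measure forward to a measure with bounded density. Consequently
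\begin{equation}\label{upper}
E_\eps(f-a)\le C_0\qquad\text{for all }a\in\R^d\text{ and }\eps\le1 .
\end{equation}
Let $\mathcal C:=[-\ell,\ell]^d$, with $\ell:=1+\max|f|$. Then $E_\eps(f-a)\to0$ as $\eps\downarrow0$, uniformly for $a\in\partial\mathcal C$. A \emph{sweepout} is a continuous map $a\mapsto u_a$ from $\mathcal C$ to $W^{1,p}(M;\R^d)$ such that $u_a=f-a$ for $a\in\partial\mathcal C$.

The next lemma is a phase-field version of the lower bounds for widths due to Almgren and Gromov \cite{Alm,Gro}.

\begin{lemma}\label{lem:waist}
There is $c_0>0$ such that, for all small $\eps$, every sweepout satisfies $\max_aE_\eps(u_a)\ge c_0$.
\end{lemma}

\begin{proof}
Let $E:=\max_aE_\eps(u_a)$. Since $p>n$, the sweepout is continuous in the uniform norm. Triangulate $\mathcal C$ by a fine regular grid, so that $\|u_a-u_{a'}\|_\infty\le\eps$ whenever $a$ and $a'$ lie in a common simplex. Each $d$-simplex $\tau$ shares vertices with at most $N(d)$ others. Choose a point $a_\tau\in\tau$ and put
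\[
Y_\tau:=\{x\in M:|u_{a_\tau}(x)|\le\eps\}.
\]
By Lemma \ref{lem:reg}(a), $Y_\tau$ is covered by at most $CE\eps^{-k}$ balls of radius $2\eps$.

Identify a fixed coordinate ball of $M$ with $B_1\subset\R^n$. Assign to the vertices of the triangulation independent, uniformly distributed points of $B_1$. Extending affinely, we obtain a random continuous map $x:\mathcal C\to B_1$.

The affine span of $x(\tau)$ is a random $d$-plane. By the Blaschke--Petkantschin formula \cite[Theorem 7.2.7]{SW}, its law has bounded density with respect to the invariant measure on affine $d$-planes. So it meets a given ball of radius $r$ with probability at most $Cr^{n-d}=Cr^k$. Therefore
\[
\mathbb P\big(x(\tau)\cap Y_\tau\ne\varnothing\big)\le CE .
\]
This event is independent of the family of events attached to simplices that share no vertex with $\tau$. The Lov\'asz local lemma \cite[Chapter 5]{AS} says that finitely many events can be avoided simultaneously if each depends on at most $N$ others and has probability at most $1/(4N+4)$. So, if $E$ is smaller than a constant $c_0>0$ independent of $\eps$, there is a map $x$ with $x(\tau)\cap Y_\tau=\varnothing$ for every $\tau$.

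For this $x$, the continuous map $a\mapsto u_a(x(a))$ has no zero in $\mathcal C$. On $\partial\mathcal C$ it equals $f(x(a))-a$, which is homotopic to $-a$ in $\R^d\setminus\{0\}$. This is impossible by degree theory.
\end{proof}

\subsection{Completion of proof of Theorem \ref{thm2}}
Write $\mathcal E(u,t):=E_{\exp(-t)}(u)$, so that $\eps\partial_\eps E_\eps=-\partial_t\mathcal E$. Fix a large $t_0$. We will find $t\in[t_0,2t_0]$ and a critical point $u$ of $\mathcal E(\cdot,t)$ such that
\begin{equation}\label{goal}
c_0\le\mathcal E(u,t)\le C_0,\qquad\ind(u)\le d,\qquad-\partial_t\mathcal E(u,t)\le2C_0/t_0 .
\end{equation}
Letting $t_0\to\infty$ then proves the theorem. From now on $t\in[t_0,2t_0]$.

\step{Step 1: No critical points at infinity.}
Let $\bar u$ be the average of $u$, and suppose that $c_0/4\le\mathcal E(u,t)\le4C_0$. Since $W_\eps\ge\eps^p$ and $p>n$, we have
\[
\|\nabla u\|_{L^p}+\|u-\bar u\|_\infty\le L,\qquad L=L(t_0).
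\]
As $|\bar u|\to\infty$, both $\Gamma_\eps(u)$ and $\nabla\Gamma_\eps(u)$ tend to zero uniformly. Since $F\tr S\ge F-C$, it follows that
\[
\partial_u\mathcal E(u,t)[u-\bar u]=\eps^p\int F\tr S+o(1)\ge\mathcal E(u,t)-C\eps^p+o(1).
\]
So, after enlarging $L$,
\begin{equation}\label{PS}
\partial_u\mathcal E(u,t)[u-\bar u]\ge c_0/8\qquad\text{if }c_0/4\le\mathcal E(u,t)\le4C_0\text{ and }|\bar u|\ge L .
\end{equation}

\step{Step 2: The finite-dimensional problem.}
Choose increasing finite-dimensional spaces $X_N$ of Lipschitz maps $M\to\R^d$. We require that they contain $f$ and the constants, and that their union contains a $C^1$-dense set of smooth maps. The function $\mathcal E$ is smooth on $X_N\times\R$. We prove \eqref{goal} for its restriction to $X_N$. To differentiate the width we use a genericity argument, as in \cite{MNS}.

Let $\mathcal K:=\{u\in X_N:\|\nabla u\|_{L^p}\le L,\ |\bar u|\le L\}$. Take $\chi\in C_c^\infty(X_N)$ equal to $1$ on an open set $O\supset\mathcal K$. For a small linear functional $b$ on $X_N$, put
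\[
\mathcal E^b(u,t):=\mathcal E(u,t)+\chi(u)\,b(u).
\]
By Step 1, $\mathcal E^b(\cdot,t)$ satisfies the Palais--Smale condition at all levels in $[c_0/2,2C_0]$. Its critical points at these levels lie in $\mathcal K$.

By Sard's theorem, there are arbitrarily small $b$ for which $-b$ is a regular value of $\partial_u\mathcal E$ on $O\times\R$. Fix such a $b$. The set $\{\partial_u\mathcal E^b=0\}\subset O\times\R$ is then a smooth curve. Apply Sard's theorem to the function $t$ on this curve. It shows that, for almost every $t$, all critical points of $\mathcal E^b(\cdot,t)$ in $O$ are nondegenerate.

Let $c(t)$ be the infimum of $\max_a\mathcal E^b(u_a,t)$ over sweepouts with values in $X_N$. By \eqref{upper} and Lemma \ref{lem:waist}, $c(t)$ lies within $\sup|\chi b|$ of the interval $[c_0,C_0]$. The function $c$ is Lipschitz, because $|\partial_t\mathcal E|\le C(t_0)\mathcal E$. Since $c(t_0)-c(2t_0)<2C_0$, there is $t\in(t_0,2t_0)$ at which nondegeneracy holds, $c$ is differentiable, and $-c'(t)\le2C_0/t_0$.

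For $t'$ near this $t$, the critical points in $\mathcal K$ lie on finitely many smooth nondegenerate branches $u^i(t')$. The value $c(t')$ is attained on a branch of index at most $d$. Indeed, otherwise the sublevel set just above $c(t')$ would arise, up to homotopy, from the one just below by attaching cells of dimension greater than $d$. An almost optimal sweepout could then be deformed, relative to $\partial\mathcal C$, to lie below the level $c(t')$.

Some branch $u^i$ of index at most $d$ thus satisfies $c(t')=\mathcal E^b(u^i(t'),t')$ along a sequence $t'\to t$, $t'\neq t$. Hence
\[
c(t)=\mathcal E^b(u^i(t),t),\qquad c'(t)=\partial_t\mathcal E(u^i(t),t).
\]
Now let $b\to0$. By compactness of $\mathcal K$, we obtain $t_N\in[t_0,2t_0]$ and a critical point $u_N\in\mathcal K$ of $\mathcal E(\cdot,t_N)|_{X_N}$. It satisfies \eqref{goal}, with the index computed in $X_N$.

\step{Step 3: Letting $N\to\infty$.}
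Along a subsequence, $t_N\to t$, and $u_N\to u$ uniformly and weakly in $W^{1,p}$. Choose $v_N\in X_N$ converging to $u$ strongly in $W^{1,p}$. Test the equation of $u_N$ with $u_N-v_N$, which tends to zero uniformly. With $\eps_N:=\exp(-t_N)$, we get
\[
\int W_{\eps_N}(u_N)\,\nabla F(\nabla u_N)\cdot(\nabla u_N-\nabla v_N)\to0 .
\]
By weak convergence, the same holds with $\nabla F(\nabla v_N)$ in place of $\nabla F(\nabla u_N)$. Since
\[
(\nabla F(A)-\nabla F(B))\cdot(A-B)\ge c|A-B|^p,
\]
we conclude that $u_N\to u$ strongly in $W^{1,p}$.

So $u$ is a critical point of $\mathcal E(\cdot,t)$, and the values of $\mathcal E$ and $\partial_t\mathcal E$ converge. The second variations also converge on each fixed space $X_{N'}$. If $\ind(u)>d$, then $Q$ is negative definite on a $(d+1)$-dimensional subspace of some $X_{N'}$. This contradicts the index bound for $u_N$ when $N$ is large. Hence \eqref{goal} holds. \qed

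\medskip
Corollary \ref{cor} follows from Theorems \ref{thm1} and \ref{thm2}, since $\|V\|(M)=\lim_j E_{\eps_j}(u_j)\ge c_0$.

\appendix
\section{Two standard lemmas}

\begin{proof}[Proof of Lemma \ref{lem:reg}]
We work in the metric $\eps^{-2}g$, on the unit ball centered at $x$. There
\[
\int_{B_1}\exp(-|U|^2/2)\,(1+|\nabla U|^p)\le C\eps^{-k}\mu(B_\eps(x)).
\]
Hence $v:=(R+1-|U|)_+$ satisfies $\|v\|^p_{W^{1,p}(B_1)}\le C(R)\,\eps^{-k}\mu(B_\eps(x))$. Since $v(x)\ge1$ and $p>n$, Morrey's inequality gives (a).

In (b), Morrey's inequality shows that $v>0$ on a ball of radius $2c(R,K)$. On that ball $U$ is bounded in $W^{1,p}$, and so in $C^\alpha$ with $\alpha=1-n/p$. By \eqref{PDE},
\[
|\dv(F\kappa\nabla U)|\le C(R)(1+|\nabla U|)^p .
\]
From here the argument is the usual one for H\"older continuous $p$-harmonic maps; see \cite[Section 3]{HL}. On a small ball $B_r$, let $H$ minimize $\int F(\nabla H)$, with the metric frozen at the center and with $H=U$ on $\partial B_r$. Morrey's inequality gives $|U-H|\le Cr^\alpha$. Testing both equations with $U-H$, we find
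\[
\int_{B_r}|\nabla U-\nabla H|^p\le Cr^\alpha\int_{B_r}(1+|\nabla U|)^p .
\]
Uhlenbeck's theorem \cite{Uhl} gives, for some $\gamma>0$,
\[
\sup_{B_{r/2}}|\nabla H|+r^\gamma[\nabla H]_{C^\gamma(B_{r/2})}\le C\Big(r^{-n}\int_{B_r}(1+|\nabla H|)^p\Big)^{1/p}.
\]
Iterating the supremum bound yields $\int_{B_r}|\nabla U|^p\le C_sr^{n-s}$ for every $s>0$. The H\"older bound and Campanato's criterion then give a H\"older estimate for $\nabla U$. Once the gradient is bounded, the system is uniformly elliptic, and Schauder theory gives the higher estimates. For fixed $u$ and $\eps$, the hypotheses hold at every point for some $R$ and $K$. So $u$ is smooth.
\end{proof}

The last lemma is a form of Allard's strong constancy lemma \cite{All2}.

\begin{lemma}\label{lem:const}
Let $\theta_j$ be smooth functions on $B_1^k$, bounded in $L^1$, that converge in the sense of distributions to a constant $\theta$. Suppose that $\nabla\theta_j=\dv A_j+a_j$, where the matrix fields $A_j$ and the vector fields $a_j$ are smooth and tend to zero in $L^1$. Then $\theta_j\to\theta$ in measure.
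\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(B_1^k)$, and let $\mathcal N$ be the fundamental solution of the Laplacian in $\R^k$. Then
\[
\chi\theta_j=\nabla\mathcal N*\dv(\chi A_j)+\nabla\mathcal N*\big(\chi a_j-A_j\nabla\chi+\theta_j\nabla\chi\big).
\]
The first term tends to zero in the sense of distributions. By the weak $(1,1)$ estimate of Calder\'on and Zygmund, it also tends to zero in measure. The second term is the convolution of a locally integrable kernel with a sequence that is bounded in $L^1$ and has fixed compact support. So it is precompact in $L^1_{\rm loc}$, and its limit must be $\chi\theta$.
\end{proof}

\end{document}
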